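# Fractured solids under determinant constraints: truncation, Young measures and relaxation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stored energies on $n\times n$ matrices, $n=2,3$, which are infinite for $\det F\le0$, blow up as $\det F\to0^+$, and control the distortion. We prove a truncation theorem that respects the constraint. A bounded sequence in $W^{1,p}$, $p>n$, whose energy is bounded outside sets of vanishing measure can be changed on sets of vanishing measure so that its energy becomes equi-integrable. The original maps may fold on the exceptional sets. We deduce that every gradient Young measure of finite energy is generated by orientation-preserving maps, and that the constrained quasiconvex envelope is a supremum of finite quasiconvex functions. We also obtain the relaxation of Griffith and cohesive fracture energies under the constraint $\det\nabla u>0$. Neither the stored energy nor its envelope is assumed polyconvex.

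## 1. Introduction

Much of the vectorial calculus of variations rests on repairing a sequence of maps on a small set at small cost. This is behind the characterization of gradient Young measures [KP], the decomposition lemma [FMP], Ambrosio's semicontinuity theorem in $SBV$ [A], and the separation of bulk and surface effects in fracture [CDSZ]. The usual repair, Lipschitz truncation, ignores the sign of the Jacobian. It therefore fails for the energies of finite elasticity (see [B, BK]).

For membranes the obstacle can be avoided. Melillo and Reggiani [MR] derive a cohesive membrane model under determinant constraints, and [NPP] treats Young measures for membranes. There the gradients are $3\times2$ matrices and the relaxed density is finite. For a solid body the gradients are square matrices, the constraint survives relaxation, and much less is known.

Koumatos, Rindler and Wiedemann [KRW] characterize orientation-preserving Young measures for $p<n$, and point out that the constraint is rigid for $p\ge n$. In the plane, Astala and Faraco [AF] treat measures of bounded distortion. Further planar results, which start from sequences of homeomorphisms, are in [AFGKK] and in the works surveyed in [BK]. Conti and Dolzmann [CD] compute the relaxation without cracks when the envelope is polyconvex. With cracks, the existence theory under the constraint also relies on polyconvexity [DL].

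**Setting of the problem.** Let $n\in\{2,3\}$, $p>n$, and let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain. Set
$$\mathcal F(u):=\int_\Omega W(\nabla u)\,dx+\int_{J_u}\psi([u],\nu_u)\,d\mathcal H^{n-1}\qquad\text{for }u\in GSBV^p(\Omega;\mathbb R^n),$$
and $\mathcal F:=+\infty$ on all other measurable maps. We write $\overline{\mathcal F}$ for its lower semicontinuous envelope with respect to convergence in measure. The expected densities of $\overline{\mathcal F}$ are the $W^{1,p}$-quasiconvex envelope, in the sense of [BM], and the $BV$-elliptic envelope:
$$\mathcal QW(F):=\inf\Big\{\int_{(0,1)^n}W(\nabla v)\,dx:\ v\in Fx+W^{1,p}_0\Big\},\qquad \mathcal B\psi(z,\nu):=\inf_\zeta\int_{J_\zeta}\psi([\zeta],\nu_\zeta)\,d\mathcal H^{n-1}.$$
Here $Q^\nu$ is a centred unit cube with two faces normal to $\nu$, and $\zeta\in SBV(Q^\nu;\mathbb R^n)$ is piecewise constant and equals $z\,1_{\{x\cdot\nu>0\}}$ near $\partial Q^\nu$.

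**Assumptions on the bulk energy.** The density $W:\mathbb M^{n\times n}\to[0,+\infty]$ is continuous and satisfies $C^{-1}\Phi\le1+W\le C\Phi$. The growth function $\Phi$ has the following properties.

- $(A_1)$ $\Phi:\mathbb M^{n\times n}\to[1,+\infty]$ is continuous and is finite exactly on $\{\det>0\}$. It is polyconvex, that is, a supremum of affine functions of the minors.
- $(A_2)$ $\Phi(FG)\le C\,\Phi(F)\Phi(G)$.
- $(A_3)$ For some $q>n-1$, we have $|F|^p+(|F|^n/\det F)^q\le C\,\Phi(F)$ whenever $\det F>0$.

The model case is
$$\Phi(F)=1+|F|^p+(\det F)^{-s},\qquad \frac np+\frac1s<\frac1{n-1}.$$
For $n=3$ this means $p>6$ and $s>2p/(p-6)$, and $W$ then satisfies the orientation-preserving hypotheses of [MR]. If the distortion term of $(A_3)$ is added to $\Phi$, all $p>n$ and $s>0$ are allowed. Powers $r\ge1$ of $|\operatorname{cof}F|$ and $\det F$ may also be added.

**Assumptions on the surface energy.** The density $\psi$ is a Borel function on $(\mathbb R^n\setminus\{0\})\times\mathbb S^{n-1}$ such that:

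- $(B_1)$ $\psi(\cdot,\nu)$ is uniformly continuous, uniformly in $\nu$;
- $(B_2)$ $\psi(z_1,\nu)\le\psi(z_2,\nu)$ whenever $C|z_1|\le|z_2|$;
- $(B_3)$ $C^{-1}\le\psi\le C$;
- $(B_4)$ $\psi(z,\nu)=\psi(-z,-\nu)$.

This covers Griffith's energy and bounded cohesive energies with activation threshold.

**Main results.** The central result is Theorem 3.1. It starts from a sequence that satisfies the constraint, with bounded energy, only outside sets of vanishing measure. It produces a sequence that satisfies the constraint almost everywhere, has equi-integrable energy, and agrees with the first one outside sets of vanishing measure. It has three consequences.

1. The Young measures generated by gradients of bounded energy are exactly the gradient $p$-Young measures of finite energy (Theorem 3.7).
2. $\mathcal QW$ is the increasing limit of the quasiconvex envelopes of the truncations $\min\{W,k(1+|F|^p)\}$ (Theorem 4.1). Thus penalizing the constraint commutes with relaxation. The possible discrepancy between the two procedures is raised in [CD] and, for incompressible materials, in [RS].
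3. $\overline{\mathcal F}$ has the densities $\mathcal QW$ and $\mathcal B\psi$ (Theorem 4.5). In particular, microcracks of bounded total area cannot be used to evade the constraint.

The proof of Theorem 3.1 has two parts. The first is a gluing lemma for uniformly close homeomorphisms of finite energy. It combines the immersion device of Kirby [Ki] and Sullivan [S] with a quantitative Schoenflies theorem. The cost of gluing is finite, but we have no useful control on how it depends on the energy, whereas truncation needs a linear bound.

The second part overcomes this loss. We group the Whitney cubes of the bad set into large clusters of finitely many shapes, whose interfaces occupy an arbitrarily small fraction of the volume. On each cluster, compactness replaces the given map by an orientation-preserving one of comparable energy. The expensive gluing is then needed only on the interfaces.

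We do not treat incompressibility, $p\le n$ or $n\ge4$. We also do not prove that $\mathcal QW$ can be computed with Lipschitz test maps.

**Plan of the paper.** Section 2 collects notation and known results. Section 3 proves the truncation theorem and characterizes the Young measures. Section 4 computes the relaxation. Appendix A contains two lemmas on polyhedral spheres, which Appendix B uses to prove Lemma 3.2.

## 2. Notations and Preliminaries

### 2.1. Basic notation

We write $\|x\|:=\max_i|x_i|$, $Q_r:=\{\|x\|<r\}$, and $(K)_r$ for the open $r$-neighbourhood of a set $K$. A cube $P$ has side $\ell(P)$, and $tP$ is the concentric open cube of side $t\ell(P)$. Matrices carry the operator norm, and $\langle A\rangle:=\max\{|A|,|A^{-1}|\}$. Constants may always depend on $n$, $p$ and $\Phi$.

Put $E(u,U):=\int_U\Phi(\nabla u)\,dx$. A continuous map $u\in W^{1,p}_{\rm loc}(U;\mathbb R^n)$ is *admissible* if $E(u,U)<\infty$. An *embedding* is a continuous injective map.

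A matrix $A$ with $\det A>0$ is a product of at most $C(1+\log\langle A\rangle)$ factors from a fixed compact subset of $\{\det>0\}$. Hence $(A_2)$ gives an exponent $m_0$ such that
$$\Phi(AFB)\le C(\langle A\rangle\langle B\rangle)^{m_0}\,\Phi(F)\qquad\text{if }\det A,\ \det B>0.\tag{2.1}$$
Preimages of null sets under an admissible map are null. So the chain rule holds for compositions on either side with orientation-preserving bi-Lipschitz maps, and these compositions are admissible.

### 2.2. Known results

**(K1)** [VM] A nonconstant $W^{1,n}_{\rm loc}$ map on a domain, with $\det\nabla u>0$ a.e. and $|\nabla u|^n/\det\nabla u\in L^q_{\rm loc}$ for some $q>n-1$, is open. Thus admissible maps are open.

**(K2)** [FG] Maps in $W^{1,p}$, $p>n$, are differentiable a.e. and satisfy the area formula. If $G$ is compactly contained in the domain and $|\partial G|=0$, then for a.e. $y$
$$\deg(u,G,y)=\sum_{x\in G\cap u^{-1}(y)}\operatorname{sgn}\det\nabla u(x).$$

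**(K3)** [Mo] For $n\le3$, an orientation-preserving homeomorphism $V\to V'$ of open subsets of $\mathbb R^n$ is a uniform limit of orientation-preserving piecewise linear (PL) homeomorphisms $V\to V'$. These are locally bi-Lipschitz.

**(K4)** [FMP] A bounded sequence in $W^{1,p}(\Omega)$ has a subsequence which, after a change on sets of vanishing measure, is bounded in $W^{1,p}$ and has $p$-equi-integrable gradients. A bounded sequence in $L^1$ has a subsequence which is equi-integrable outside sets of vanishing measure.

**(K5)** [CDSZ, Theorem 3.8; see also MR, Appendix A] Let $f$ be quasiconvex with $c|F|^p-C\le f\le C(1+|F|^p)$. If $W$ is replaced by $f$ in $\mathcal F$, the envelope is $\int_\Omega f(\nabla u)+\int_{J_u}\mathcal B\psi([u],\nu_u)$ on $GSBV^p$, and $+\infty$ elsewhere.

### 2.3. Injectivity and compactness

**Lemma 2.1.** *Let $w$ be admissible on $U$. Then $w$ is injective near a.e. point. If $w$ is an embedding, then:*

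*(i) for every compact $K\subset U$ there is $\delta>0$ such that every admissible $v$ with $|v-w|\le\delta$ on $U$ is injective on $K$;*

*(ii) every admissible $v$ that equals $w$ outside a compact subset of $U$ is an embedding.*

*Proof.* An open map that takes a value twice takes all nearby values at least twice. By (K1) and (K2), an admissible $v$ is therefore injective on $G\cap v^{-1}(V)$ whenever $V$ is open and $\deg(v,G,\cdot)\le1$ a.e. in $V$.

For the first claim, take for $G$ a small ball around a point of differentiability with $\det\nabla w>0$. For (i), take $K\subset G\Subset U$ and a small neighbourhood $V$ of $w(K)$. For (ii), exhaust $U$ by sets $G$ and take $V=\mathbb R^n$. ∎

**Lemma 2.2.** *Let $u_j\rightharpoonup w$ in $W^{1,p}(U)$, with $U$ a bounded Lipschitz domain, and let $|B_j|\to0$. Then*
$$E(w,U)\le\liminf_jE(u_j,U\setminus B_j).$$
*If the right-hand side is finite and each $u_j$ is injective on $U\setminus B_j$, then $w$ is an embedding.*

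*Proof.* Let $N$ be an affine function of the minors. Since $p>n$, we have $N(\nabla u_j)1_{U\setminus B_j}\rightharpoonup N(\nabla w)$ in $L^1$. Apply this with functions $N\le\Phi$ on the sets of a finite partition of $U$, and take the supremum. This gives the inequality.

For compact $K\subset U$, uniform convergence and the area formula give
$$\int_K\det\nabla w=\lim_j\int_{K\setminus B_j}\det\nabla u_j\le\limsup_j|u_j(K)|\le|w(K)|.$$
So almost every value is taken at most once. Being open, $w$ is injective. ∎

## 3. Approximation results

**Theorem 3.1 (Truncation under the determinant constraint).** *Let $u_j\rightharpoonup u$ in $W^{1,p}(\Omega;\mathbb R^n)$, and let $B_j\subset\Omega$ be measurable sets with*
$$|B_j|\to0,\qquad\sup_j\int_{\Omega\setminus B_j}W(\nabla u_j)\,dx<\infty.$$
*Then, along a subsequence, there are admissible maps $v_j\rightharpoonup u$ in $W^{1,p}$ such that:*

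*(i) $|\{v_j\ne u_j\}|\to0$;*

*(ii) $W(\nabla v_j)$ is equi-integrable on $\Omega$;*

*(iii) $v_j=u$ outside a compact subset of $\Omega$, and $v_j$ is injective if $u$ is.*

We begin with a cut-off near the identity, proved in Appendix B. It is important that $\varepsilon_*$ does not depend on the energy.

**Lemma 3.2.** *There are $\varepsilon_*\in(0,1)$ and $R_*\ge1$, depending only on $n$, with the following property. Let $U$ be the interior of a finite union of closed cubes of the lattice $h\mathbb Z^n$. Let $u$ be an admissible embedding of $(U)_{R_*h}$ with energy at most $M$ and $|u-\mathrm{id}|\le\varepsilon_*h$. Then there is $v\in\mathrm{id}+W^{1,p}_0(U)$ such that*
$$|v-\mathrm{id}|\le R_*h,\qquad E(v,U)\le C(U,h,M),$$
*and $v=u$ on every closed lattice cube contained in $U$.*

**Lemma 3.3 (Gluing two maps).** *Let $G_1$ be a bounded open set, $G_2$ an open cube, and $D\Subset G_1\cup G_2$ open. For all $\lambda,\varepsilon>0$ there is $\delta>0$, and then for every $M$ there is $M'$, such that the following holds. Suppose that*
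$$E(w_1,G_1)\le M,\qquad E(w_2,G_2)\le\lambda,\qquad|w_1-w_2|\le\delta\ \text{ on }G_1\cap G_2,$$
*and that $w_2$ is an embedding. Then there is an admissible $v$ on $D$ with $E(v,D)\le M'$, with $v=w_1$ near $D\setminus G_2$, and with $|v-w_2|\le\varepsilon$ on $D\cap G_2$.*

*Proof.* The compact sets $K_1:=\overline D\setminus G_2$ and $K_2:=\overline D\setminus G_1$ are disjoint. If one of them is empty, $w_2$ or $w_1$ will do. Otherwise put $d:=\operatorname{dist}(\cdot,K_1)$, $5\sigma:=\operatorname{dist}(K_1,K_2)$, and
$$S:=\overline D\cap\{\sigma\le d\le4\sigma\},\qquad S_1:=S\cap\{d\le2\sigma\},\qquad S_2:=S\cap\{d\ge3\sigma\}.$$
These are compact subsets of $G:=G_1\cap G_2$.

After a translation in the target, $w_2$ belongs to the family $\mathcal K$ of embeddings of $G_2$ that have energy at most $\lambda$ and vanish at the centre. By Lemma 2.2, $\mathcal K$ is compact in $C(\overline{G_2})$. So it suffices to find, for each $w\in\mathcal K$, a number $\delta_w\in(0,\varepsilon/4)$ independent of $M$ such that $v$ exists whenever $|w_i-w|\le2\delta_w$ on $G$ for $i=1,2$. A finite subcover then gives $\delta$ and $M'$.

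Let $U_i$ be the interior of the union of the closed cubes of $h\mathbb Z^n$ that meet $(S_i)_{5h}$. Fix $h$ so small that:

- $U_1$ and $U_2$ are disjoint;
- $S':=(S)_{(R_*+10)h}\Subset G$;
- $w$ varies by at most $\varepsilon/2$ over distances $(R_*+1)h$.

By (K3) there is a PL homeomorphism $\gamma:w(G)\to G$ with $|\gamma-w^{-1}|<\varepsilon_*h/2$. If $\delta_w$ is small, then $w_i(S')$ lies in a fixed compact subset of $w(G)$, and $|\gamma\circ w_i-\mathrm{id}|\le\varepsilon_*h$ on $S'$. By Lemma 2.1(i) we may also assume that $w_i$ is injective on $S'$.

Lemma 3.2, applied to $\gamma\circ w_i$, gives a map $v_i$ on $U_i$. Let $\tilde v:=v_i$ on $U_i$ and $\tilde v:=\mathrm{id}$ elsewhere. On $D$ define
$$v:=w_1\ \text{ on }\{d<\sigma\},\qquad v:=\gamma^{-1}\circ\tilde v\ \text{ on }S,\qquad v:=w_2\ \text{ on }\{d>4\sigma\}.$$
The definitions match, because $\gamma^{-1}\circ\tilde v=w_i$ near $S_i$. The energy bound follows from (2.1). On $S$ we have $|w^{-1}\circ v-\mathrm{id}|\le(R_*+1)h$, hence $|v-w|\le\varepsilon/2$. ∎

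The *Whitney cubes* of a bounded open set $O$ are the maximal closed dyadic cubes $P$ with $3P\subset O$. They have the following standard properties.

- The cube $7P$ meets $\mathbb R^n\setminus O$, and the cubes $2P$ have bounded overlap.
- Touching cubes have sides within a factor $2$ of each other.
- Cubes that do not touch are at distance at least half the larger side.

We count *steps* in the graph of touching cubes. The next proof follows the colouring scheme of Tukia and Väisälä [TV].

**Lemma 3.4 (Gluing many maps).** *There is $N_0=N_0(n)$ such that for each $\lambda$ there are $\varepsilon(\lambda)>0$ and $M(\lambda)$ with the following property. Let $\mathcal W$ be any family of Whitney cubes of $O$, and let $u$ be a map defined on the cubes $2P$, $P\in\mathcal W$. Suppose that for each $P\in\mathcal W$ we are given an embedding $w_P$ of $2P$ with*
$$E(w_P,2P)\le\lambda|P|,\qquad|w_P-u|\le\varepsilon(\lambda)\ell(P).$$
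*Then there is a $W^{1,p}_{\rm loc}$ map $v$ on a neighbourhood of $\bigcup\mathcal W$ such that, for every $P\in\mathcal W$,*
$$E(v,P)\le M(\lambda)|P|,\qquad|v-u|\le\ell(P)\ \text{ on }P.$$
*Moreover, $v=w_P$ on $P$ if the maps attached to the cubes within $N_0$ steps of $P$ are restrictions of a single map.*

*Proof.* Colour $\mathcal W$ with $N=N(n)$ colours so that touching cubes have different colours. For $0\le c\le N$ put $t_c:=\frac98-\frac c{16N}$. Let $V_c$ be the union of the cubes $t_cP$ with $P$ of colour at most $c$. We construct $v_c$ on $V_c$ so that, for these cubes,
$$E(v_c,t_cP)\le M_c|P|,\qquad|v_c-u|\le\varepsilon_c\ell(P)\ \text{ on }t_cP.$$

Let $P$ have colour $c$, and let $P'$ range over the cubes of lower colour that touch $P$. Put
$$G_1:=\bigcup t_{c-1}P',\qquad G_2:=t_{c-1}P,\qquad D:=t_cP\cup\bigcup t_cP'.$$
If $v_{c-1}=w_P$ on $G_1\cap G_2$, take their common extension. Otherwise rescale source and target by $\ell(P)$ and glue the two maps by Lemma 3.3. The sets $G_2$ belonging to one colour have disjoint closures, so these operations do not interfere. They define $v_c$.

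Only finitely many rescaled triples $(G_1,G_2,D)$ occur. Let $\delta(\lambda,\varepsilon)$ serve for all of them. Since it does not depend on $M$, we can first choose, going backwards,
$$\varepsilon_N:=1,\qquad\varepsilon_{c-1}:=\min\{\varepsilon_c/4,\ \delta(\lambda,\varepsilon_c/4)/3\},$$
and then determine $M_1,\dots,M_N$ going forwards. Take $\varepsilon(\lambda):=\varepsilon_0$ and $v:=v_N$. Each stage depends only on data within two steps, so $N_0:=2N$ works. ∎

The next lemma is a multiscale form of the shifting argument of [HM].

**Lemma 3.5 (Clusters).** *Let $R\in\mathbb N$. Any family $\mathcal W$ of Whitney cubes of $O$ can be partitioned into clusters such that:*

*(i) up to translation and dilation, each cluster belongs to a finite list that depends only on $R$ and $n$;*

*(ii) the cubes lying within $N_0$ steps of a different cluster have total volume at most $C|O|/R$.*

*Proof.* Choose $i\in\{0,\dots,R-1\}$ uniformly at random, and put $\ell_b:=2^{-i-bR}$ for $b\in\mathbb Z$. For each $b$ take a cubical grid of side $R\ell_b$, translated by a uniformly chosen vector of $\ell_b\{0,\dots,R-1\}^n$. A cluster consists of the cubes with $\ell_{b+1}<\ell(P)\le\ell_b$ that lie in one cell of the $b$-th grid. This gives (i).

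The cubes within $N_0$ steps of $P$ have sides within a factor $2^{N_0}$ of $\ell(P)$, and they lie within distance $C\ell(P)$ of $P$. With probability at least $1-C/R$ they all belong to the cluster of $P$. Taking expectations gives (ii). ∎

**Proposition 3.6.** *Let $u$ be an admissible embedding of a ball $U$. Let $u_j\rightharpoonup u$ in $W^{1,p}(U)$, with $u_j=u$ outside a fixed compact set $K\subset U$. Suppose that $|B_j|\to0$ and that*
$$a_j:=|\nabla u_j|^p+\Phi(\nabla u)+\Phi(\nabla u_j)1_{U\setminus B_j}$$
*is equi-integrable. Given $\eta>0$, for all large $j$ there are an admissible $v$ and an open set $O$, containing $B_j$ up to a null set, such that*
$$v=u_j\ \text{ on }U\setminus O,\qquad E(v,U\cap O)\le\eta,$$
*and $v=u$ outside a compact subset of $U$.*

*Proof. Step 1: injectivity outside a small set.* The maps $u_j$ and $u$ agree near $\partial U$. By (K2), the signed number of preimages under $u_j$ is $0$ or $1$ at a.e. point. Hence a.e. point outside $u_j(B_j)$ has at most one preimage. Let $Y_j$ be a Borel set that contains $u_j(B_j)$ and the exceptional points, with $|Y_j|=|u_j(B_j)|$. Put $B_j':=u_j^{-1}(Y_j)$.

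Then $u_j$ is injective outside $B'_j$. By the area formula,
$$\int_{B_j'\setminus B_j}\det\nabla u_j\le|Y_j|+\int_{B_j}|\det\nabla u_j|\le2\int_{B_j}|\det\nabla u_j|\to0.$$
Since $\Phi(F)\to\infty$ uniformly as $\det F\to0$, it follows that $|B_j'|\to0$. We replace $B_j$ by $B_j'$.

*Step 2: the bad set.* Extend $a_j$ by zero, and let $\mathcal M$ be the uncentred maximal operator over cubes. Choose $\delta_j\to0$ with $|B_j|/\delta_j\to0$. For a large number $\lambda$, fixed in Step 4, set
$$O:=\{\mathcal Ma_j>\lambda\}\cup\{\mathcal M1_{B_j}>\delta_j\}.$$
For large $j$ we have $|O|\le C/\lambda$. Every Whitney cube of $O$ satisfies
$$\int_{2P}a_j\le7^n\lambda|P|,\qquad|B_j\cap2P|\le7^n\delta_j|P|.\tag{3.1}$$

Put $4d:=\operatorname{dist}(K,\partial U)$. If $\lambda$ is large, all Whitney cubes are small. We may then assume that the doubles of the cubes within $N_0$ steps of any given cube have a union of diameter less than $d/2$. Let $\mathcal W$ consist of the Whitney cubes that meet $(K)_{2d}$. Partition it by Lemma 3.5, with $R$ also fixed in Step 4. For a cluster $\mathcal C$ write $U_{\mathcal C}:=\bigcup_{P\in\mathcal C}2P$.

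*Step 3: replacement on a cluster.* Put $\lambda':=2\cdot7^n\lambda$. We claim that for large $j$ every cluster carries a map $w_{\mathcal C}$ on $U_{\mathcal C}$ such that, for all $P\in\mathcal C$, it is an embedding of $2P$ and
$$E(w_{\mathcal C},2P)\le2\int_{2P}a_j,\qquad|w_{\mathcal C}-u_j|\le\varepsilon(\lambda')\ell(P)\ \text{ on }2P.\tag{3.2}$$

Suppose this fails for a cluster $\mathcal C_j$ along a subsequence. By Lemma 3.5(i), after translating and dilating source and target we may assume that $\mathcal C_j=\mathcal C$ is fixed. Subtract a suitable constant on each component of $U_{\mathcal C}$. By (3.1), a subsequence of the rescaled maps converges, weakly in $W^{1,p}$ and uniformly on each $2P$, to a map $w$.

Again by (3.1), the rescaled sets $B_j$ have vanishing measure in $U_{\mathcal C}$. We may assume that the finitely many rescaled integrals of $a_j$ converge. Their limits are positive because $a_j\ge1$. By Lemma 2.2 and Step 1, the map $w$, scaled back, has all the required properties for large $j$. This contradiction proves the claim.

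For some clusters we make the particular choice $w_{\mathcal C}:=u$.

- If $U_{\mathcal C}\cap K=\emptyset$, this satisfies (3.2) because $u_j=u$ there.
- If $\operatorname{diam}U_{\mathcal C}\ge d$, it satisfies (3.2) for large $j$. Indeed, all cubes of $\mathcal C$ have side at least $c(R)d$, and $u_j\to u$ uniformly.

All other clusters lie in $(K)_d$.

*Step 4: gluing.* Apply Lemma 3.4 with $\lambda'$, with the reference map $u_j$, and with $w_P:=w_{\mathcal C}|_{2P}$ for $P\in\mathcal C$. On the cubes of $\mathcal W$ not contained in $(K)_{2d}$ we get $v=u=u_j$. Extend $v$ by $u_j$ to the rest of $U$.

Away from the cubes of Lemma 3.5(ii), no gluing has taken place. Therefore
$$E(v,U\cap O)\le C\int_Oa_j+C\,M(\lambda')\,\frac{|O|}R,$$
with $C$ independent of $\lambda$ and $R$. By equi-integrability, we choose $\lambda$ so that the first term is at most $\eta/2$. We then choose $R$ so that the second term is at most $\eta/2$. Finally we take $j$ large.

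On $O$ the map $v-u_j$ is locally Sobolev and has gradient in $L^p$. It also satisfies $|v-u_j|\le\operatorname{dist}(\cdot,\partial O)$. Its extension by zero is thus in $W^{1,p}$, and $v$ is admissible. ∎

*Proof of Theorem 3.1.* By Lemma 2.2, $u$ is admissible. By (K4), after passing to a subsequence, changing $u_j$ and enlarging $B_j$, we may assume that $|\nabla u_j|^p$ and $\Phi(\nabla u_j)1_{\Omega\setminus B_j}$ are equi-integrable.

Fix $\eta>0$. By Lemma 2.1 and Vitali's theorem, there are finitely many disjoint balls $U_i\Subset\Omega$ on each of which $u$ is injective, and smaller concentric closed balls $K_i$ with $|\Omega\setminus\bigcup K_i|<\eta$. Choose cut-off functions $\chi_j$ supported in $\bigcup K_i$ such that
$$\Big|\bigcup K_i\setminus\{\chi_j=1\}\Big|\to0,\qquad\|\nabla\chi_j\|_{L^\infty}\|u_j-u\|_{L^\infty}\to0.$$
Proposition 3.6 applies in each $U_i$ to $u+\chi_j(u_j-u)$, with exceptional sets $B_j\cup\{0<\chi_j<1\}$. We extend the resulting maps by $u$.

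For large $j$ we obtain an admissible $v$, equal to $u$ near $\partial\Omega$, with $|\{v\ne u_j\}|\le3\eta$ and
$$\Phi(\nabla v)\le\Phi(\nabla u)+\Phi(\nabla u_j)1_{\Omega\setminus B_j}+e,\qquad\|e\|_{L^1}\le\eta.$$
Letting $\eta=\eta_j\to0$ slowly gives (i) and (ii), and hence weak convergence. Lemma 2.1(ii) gives (iii). ∎

A *gradient $p$-Young measure* with underlying map $u$ is a Young measure generated by $\nabla u_j$ for some sequence $u_j\rightharpoonup u$ in $W^{1,p}$, with no constraint imposed. By [KP], these are the measures with finite $p$-th moment and barycentre $\nabla u$ that satisfy Jensen's inequality a.e. for quasiconvex functions of $p$-growth.

**Theorem 3.7 (Young measures).** *For a Young measure $(\nu_x)_{x\in\Omega}$ on $\mathbb M^{n\times n}$ the following are equivalent.*

*(a) It is generated by the gradients of Sobolev maps $v_j$ with $\sup_j\int_\Omega W(\nabla v_j)<\infty$.*

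*(b) It is a gradient $p$-Young measure and $\int_\Omega\langle\nu_x,W\rangle\,dx<\infty$.*

*In this case $v_j$ can be chosen so that $W(\nabla v_j)$ is equi-integrable and $v_j$ equals the underlying map $u$ near $\partial\Omega$. If $u$ is injective, these $v_j$ are homeomorphisms onto $u(\Omega)$.*

*Proof.* The implication (a)⇒(b) follows from coercivity and from $W\ge0$ being continuous. Assume (b), and let $u_j\rightharpoonup u$ be a generating sequence. If $k_j\to\infty$ slowly enough, then $\int_\Omega\min\{W(\nabla u_j),k_j\}$ stays bounded. Theorem 3.1 applies with $B_j:=\{W(\nabla u_j)>k_j\}$. By its property (i), the Young measure is unchanged. When $u$ is injective, $v_j$ and $u$ have the same degree, hence the same image. ∎

## 4. Relaxation under Orientation-Preservation Constraints

### 4.1. Properties of $\mathcal QW$, and lower bound

Since minors are null Lagrangians, $(A_1)$ gives
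$$C^{-1}\Phi\le1+\mathcal QW\le C\Phi.\tag{4.1}$$
The functions $W_k(F):=\min\{W(F),k(1+|F|^p)\}$ are continuous and have standard $p$-growth. So $\mathcal QW_k$ is their usual quasiconvex envelope.

**Theorem 4.1.** *We have $\mathcal QW=\sup_k\mathcal QW_k$.*

*Proof.* The inequality $\ge$ is clear. Suppose that the supremum is finite at $F$. On the unit cube choose $u_k\in Fx+W^{1,p}_0$ with $\int W_k(\nabla u_k)\le\mathcal QW_k(F)+1/k$. This sequence is bounded in $W^{1,p}$. The sets $B_k:=\{W_k(\nabla u_k)<W(\nabla u_k)\}$ have measure at most $C/k$.

Along a subsequence, Theorem 3.1 gives maps $v_k\in Fx+W_0^{1,p}$. By (i) and (ii),
$$\mathcal QW(F)\le\int W(\nabla v_k)\le\int W_k(\nabla u_k)+\int_{B_k\cup\{v_k\ne u_k\}}W(\nabla v_k)\le\mathcal QW_k(F)+o(1).\qquad∎$$

In particular, within our class, $W^{1,p}$-quasiconvexity implies *closed* $W^{1,p}$-quasiconvexity, that is, Jensen's inequality for all homogeneous gradient $p$-Young measures. The relation between these notions is discussed in [AFGKK].

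Define
$$\mathcal F_0(u):=\int_\Omega\mathcal QW(\nabla u)\,dx+\int_{J_u}\mathcal B\psi([u],\nu_u)\,d\mathcal H^{n-1}$$
on $GSBV^p(\Omega;\mathbb R^n)$, and $\mathcal F_0:=+\infty$ elsewhere.

**Proposition 4.2.** *We have $\overline{\mathcal F}\ge\mathcal F_0$.*

*Proof.* Apply (K5) with $f=\mathcal QW_k\le W$. Then let $k\to\infty$, using Theorem 4.1 and monotone convergence. ∎

### 4.2. Upper bound

For the bulk term we adapt the composition and averaging argument of [CD] to maps with jumps.

**Lemma 4.3.** *If $u\in GSBV^p$ and $E(u,\Omega)<\infty$, then*
$$\overline{\mathcal F}(u)\le\int_\Omega\mathcal QW(\nabla u)\,dx+\int_{J_u}\psi([u],\nu_u)\,d\mathcal H^{n-1}.$$

*Proof. Step 1: composition.* Let $\varphi\in\mathrm{id}+W^{1,p}_0(Q_1)$ be admissible, and extend it by the identity. By Lemma 2.1(ii) it maps $Q_1$ into itself. For $w\in GSBV^p(Q_3)$ and $y\in Q_1$ put $w_y:=w(y+\varphi(\cdot))$ on $Q_2$.

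We claim that, for a.e. $y$, the map $w_y$ belongs to $GSBV^p$ and $\nabla w_y=\nabla w(y+\varphi)\nabla\varphi$. We also claim that
$$\int_{Q_1}\mathcal H^{n-1}(J_{w_y})\,dy\le\mathcal H^{n-1}(J_w)\int_{Q_2}|\nabla\varphi|.\tag{4.2}$$

Suppose first that $w$ is piecewise Lipschitz with polyhedral jump set. For a face $T$ with normal $\nu$, apply the coarea formula to $\varphi\cdot\nu$, and then integrate in the components of $y$ tangent to $T$. The face contributes at most $\mathcal H^{n-1}(T)\int|\nabla\varphi|$, which proves the claim in this case.

In general, [CT] provides such maps $w^k\to w$ in measure, with $\nabla w^k\to\nabla w$ in $L^p$ and $\limsup\mathcal H^{n-1}(J_{w^k})\le\mathcal H^{n-1}(J_w)$. By Fubini's theorem, along a subsequence and for a.e. $y$, we have $w^k_y\to w_y$ in measure and $\nabla w^k_y\to\nabla w(y+\varphi)\nabla\varphi$ in $L^p$. Fatou's lemma and Ambrosio's closure theorem [AFP] prove the claim.

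*Step 2: local construction.* Almost every $x_0$ is a point of approximate continuity of $u$ and a Lebesgue point of $\nabla u$, $\Phi(\nabla u)$ and $\mathcal QW(\nabla u)$. It also satisfies $\mathcal H^{n-1}(J_u\cap(x_0+Q_r))=o(r^n)$.

Put $F:=\nabla u(x_0)$ and fix $\eta>0$. Choose $\varphi$ as in Step 1 such that the mean of $W(F\nabla\varphi)$ over $Q_1$ is at most $\mathcal QW(F)+\eta$. For $y\in x_0+Q_r$ define
$$v(x):=u\big(y+r\varphi((x-y)/r)\big).$$
This map equals $u$ outside the cube $P:=y+\overline{Q_r}$, which contains $x_0$.

For a.e. $\xi\in Q_1$, the mean over $y$ of $W(\nabla u(y+r\varphi(\xi))\nabla\varphi(\xi))$ tends to $W(F\nabla\varphi(\xi))$ as $r\to0$. By $(A_2)$ it is bounded by $C\Phi(F)\Phi(\nabla\varphi(\xi))$ for small $r$. We use dominated convergence, (4.2) and approximate continuity. For every small $r$ they give some $y$ with
$$\int_P\big(W(\nabla v)+\min\{|v-u|,1\}\big)\,dx+\mathcal H^{n-1}(J_v\cap P)\sup\psi\le\int_P\big(\mathcal QW(\nabla u)+2\eta\big)\,dx.$$
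The mean over $y$ of $\int_P\min\{|v-u|,1\}$ is $o(r^n)$, so we may also require this integral to be at most $\eta|P|$.

*Step 3: covering.* By Vitali's theorem, finitely many disjoint such cubes cover $\Omega$ up to a set on which $\int W(\nabla u)\le\eta$. Make the replacement in each cube, and let $\eta\to0$. ∎

**Lemma 4.4.** *Let $u\in GSBV^p$ with $E(u,\Omega)<\infty$, and let $\eta>0$. There is $v\in GSBV^p$, equal to $u$ outside a set $Z$, such that $E(v,Z)\le\eta$ and*
$$\int_{J_v}\psi([v],\nu_v)\,d\mathcal H^{n-1}\le\int_{J_u}\mathcal B\psi([u],\nu_u)\,d\mathcal H^{n-1}+\eta.$$

*Proof.* For $x_0\in J_u$ write $\nu:=\nu_u(x_0)$, $a^\pm:=u^\pm(x_0)$ and $u_r(\xi):=u(x_0+r\xi)$. At $\mathcal H^{n-1}$-a.e. $x_0$ the following hold as $r\to0$:

- $E(u,x_0+rQ^\nu)=o(r^{n-1})$;
- $u_r\to a^\pm$ in measure on $Q^\nu\cap\{\pm\xi\cdot\nu>0\}$;
- $\mathcal H^{n-1}(J_{u_r}\cap\overline{Q^\nu}\cap\{|\xi\cdot\nu|\ge\tau\})\to0$ for every $\tau>0$.

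Fix an almost optimal competitor for $\mathcal B\psi(a^+-a^-,\nu)$, add $a^-$ to it, and call the result $\zeta$. Fix a small $\tau>0$. Let $T^+:Q^\nu\to Q^\nu$ be the identity on $\{\xi\cdot\nu\ge2\tau\}$, and let it compress the coordinate $\xi\cdot\nu\in[-\frac12,2\tau]$ affinely onto $[\tau,2\tau]$. Define $T^-$ symmetrically. Both maps are bi-Lipschitz and preserve orientation.

The functions $\min\{|u_r\circ T^\pm-a^\pm|,1\}$ tend to $0$ in $BV(Q^\nu)$. By the coarea and trace inequalities, there are $t_r\in(\tau/2,\tau)$ such that the sets $Z^\pm_r:=\{|u_r\circ T^\pm-a^\pm|>t_r\}$ have vanishing perimeter in $\mathbb R^n$. Define
$$v_r:=u_r\circ T^\pm\ \text{ on }\{\zeta=a^\pm\}\setminus Z_r^\pm,\qquad v_r(\xi):=\zeta(\xi)+r\xi\ \text{ on the rest of }Q^\nu,$$
and $v_r:=u_r$ outside $Q^\nu$.

For small $r$ we have $|v_r-\zeta|\le\tau$ on $Q^\nu$. Also $\mathcal H^{n-1}(\overline{Q^\nu}\cap J_{v_r}\setminus J_\zeta)\le C\tau+o(1)$. By $(B_1)$ and $(B_3)$, the surface energy of $v_r$ in $\overline{Q^\nu}$ exceeds $\mathcal B\psi(a^+-a^-,\nu)$ by as little as we wish. In the original variables, (2.1) bounds its bulk energy by $C_\tau E(u,x_0+rQ^\nu)=o(r^{n-1})$.

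By Morse's covering theorem, finitely many disjoint such cubes cover $J_u$ up to a set of arbitrarily small area. We take them centred at points where $J_u$ has density one and $\mathcal B\psi([u],\nu_u)$ has a Lebesgue point. Summing the estimates proves the lemma. ∎

### 4.3. Main result

**Theorem 4.5.** *Let $n\in\{2,3\}$ and $p>n$. Under $(A_1)$–$(A_3)$ and $(B_1)$–$(B_4)$ we have $\overline{\mathcal F}=\mathcal F_0$. In particular, $\mathcal F$ is lower semicontinuous with respect to convergence in measure whenever $W=\mathcal QW$ and $\psi=\mathcal B\psi$.*

*Proof.* The lower bound is Proposition 4.2. If $\mathcal F_0(u)<\infty$, then $E(u,\Omega)<\infty$ by (4.1). Let $v$ be given by Lemma 4.4. Lemma 4.3 and (4.1) give $\overline{\mathcal F}(v)\le\mathcal F_0(u)+C\eta$. Since $\Phi\ge1$, we have $|\{v\ne u\}|\le\eta$. Letting $\eta\to0$ concludes the proof. ∎

## Appendix A

A point has *height* at most $H$ if its coordinates are rational with denominators at most $H$. A polyhedron has height at most $H$ if it is a finite union of simplices whose vertices do. We write $I(\Sigma)$ for the bounded complementary component of an $(n-1)$-sphere $\Sigma\subset\mathbb R^n$.

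The first lemma tracks the constants in Mazur's infinite repetition [Ma], as used by Gehring [Ge] for quasiconformal maps.

**Lemma A.1.** *Let $H\ge2$ be an integer, and let $\Sigma\subset Q_9$ be a polyhedral $(n-1)$-sphere of height at most $H$. There are an open set $D$ with $I(\Sigma)\subset D\subset(I(\Sigma))_{1/H}$ and a locally $H^C$-bi-Lipschitz homeomorphism $g:Q_1\to D$, where $C=C(n)$.*

*Proof. Step 1: a triangulation.* Cut $\overline{Q_{10}}$ by all hyperplanes spanned by its points of height at most $2H$. The cells have diameter less than $1/H$, and $\Sigma$ is a union of cells. By Cramer's rule their vertices have height at most $H^C$.

Take a derived subdivision, choosing in each cell the barycentre of a maximal affinely independent set of its vertices. We obtain a triangulation of height $H^C$, with at most $H^C$ simplices, in which $\Sigma$ is a full subcomplex. Each $n$-simplex has volume at least $H^{-C}$. It is therefore an $H^C$-bi-Lipschitz affine image of the standard simplex.

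*Step 2: a collar.* Let $t$ be the piecewise affine function equal to $1$ at the vertices in $\Sigma$ and to $0$ at the others. The set $\{t\ge\frac12\}$ is a regular neighbourhood of $\Sigma$, hence a product $\Sigma\times[-1,1]$ (see [RoS]). Its outer boundary $\Sigma'$ is a sphere with a triangulation of height $H^C$.

Let $T$ be a closed regular simplex with centre $0$ and inradius $1$. There is a PL homeomorphism $\gamma:\partial T\to\Sigma'$ which is $H^C$-bi-Lipschitz on each simplex. For $n=2$ this is clear. For $n=3$ we use the theorem of [FPP]: a plane triangulation with $m$ vertices has a straight-line drawing with vertices in $\{0,\dots,2m\}^2$. Its triangles have area at least $\frac12$. Identify the drawing affinely with one face of $T$. Then split the remaining triangle of $\Sigma'$ into three, and send these to the other faces.

Each $\gamma(\theta)$ is uniquely the midpoint of points $a\in\Sigma$ and $b\in\{t=0\}$ lying in a common simplex. Define
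$$G(s\theta):=sa+(1-s)b,\qquad\theta\in\partial T,\quad\tfrac1{100}<s<\tfrac12.$$
Put $D:=I(\Sigma)\cup\{t>\frac1{100}\}$. In $\mathbb R^n\cup\{\infty\}$ consider the closed sets
$$K_1:=\tfrac1{100}T,\qquad K_2:=(\operatorname{int}\tfrac12T)^c,\qquad K_1':=D^c,\qquad K_2':=\overline{I(\Sigma')}.$$
Then $G$ is a homeomorphism of $(K_1\cup K_2)^c$ onto $(K_1'\cup K_2')^c$. Checking simplex by simplex, it is locally $H^C$-bi-Lipschitz. Since $t(G(s\theta))=s$, the point $G(x)$ approaches $K'_i$ exactly when $x$ approaches $K_i$.

*Step 3: normalization.* In an $n$-simplex with a facet in $\Sigma$, the point $b$ is a fixed vertex. There $G(s\theta)=b+2s(\gamma(\theta)-b)$, so $G$ is affine wherever $\gamma$ is. After composing with an affine map, $G$ is the identity on a ball of radius $\eta\ge H^{-C}$ centred at some $z\in\frac1{10}\partial T$.

The sphere $\{|x|=|z|\}$ separates $K_1$ from $K_2$. Conjugate by $x\mapsto\eta(x-z)/|x-z|^2$, keeping the notation. These changes are $H^C$-bi-Lipschitz for the spherical metric. Now all four sets lie in the closed unit ball, and $G$ is the identity outside it. A hyperplane separates $K_1$ from $K_2$, at distance at least $H^{-C}$ from both.

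*Step 4: repetition.* Let $e$ be a vector of length $3$ parallel to this hyperplane. There is an $H^C$-bi-Lipschitz shear $S$ that equals $x-e$ on a half-space around $K_1$ and equals $x$ on a half-space around $K_2$. Let $G_\infty$ equal $G(x-je)+je$ on the unit ball centred at $je$, for $j=0,1,\dots$, and the identity elsewhere. Put
$$\Theta:=G_\infty\circ S\circ G_\infty^{-1},\qquad Y:=\mathbb R^n\setminus\bigcup_{j\ge0}\big((K_1'\cup K_2')+je\big).$$
Then $\Theta$ maps $Y$ homeomorphically onto $Y\setminus(K_1-e)$.

Near $K_2'+je$, for $j\ge0$, it is the identity. Near $K_1'+je$, for $j\ge1$, it equals $x-e$. Extend it over these sets by the same formulas. We obtain a locally $H^C$-bi-Lipschitz homeomorphism of $\mathbb R^n\setminus K_1'$ onto $\mathbb R^n\setminus(K_1-e)$.

Since $|\Theta(x)-x|\le7$, the same bound holds for the spherical metric, including at $\infty$. Translate by $e$ and undo Step 3. This identifies $D$ with the complement of $\frac1{100}T$ in the sphere, which is a fixed bi-Lipschitz image of $Q_1$. ∎

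We use an operation which we call *capping*. Take $m$ disjoint polygonal circles on the boundary of a cube with centre $c$, all missing a point $o$ of that boundary. Each bounds a disc $\Delta_j$ that misses $o$. Number them so that $\Delta_i\subset\Delta_j$ implies $i\le j$, and put $t_j:=1-j/(m+1)$. The sets
$$\{c+t(x-c):x\in\partial\Delta_j,\ t_j\le t\le1\}\cup\{c+t_j(x-c):x\in\Delta_j\}$$
are disjoint polyhedral discs spanning the circles. In a square, the same formula joins non-crossing pairs of boundary points by disjoint arcs.

Put $A:=Q_9\setminus\overline{Q_1}$. Consider an admissible embedding $f$ of $A$ with
$$\|f-\mathrm{id}\|\le\tfrac12,\qquad E(f,A)\le M.\tag{A.1}$$
Let $\varrho:=\min\{6,\max\{3,\|f\|\}\}$, extended by $3$ on $\overline{Q_1}$ and by $6$ outside $Q_9$. For $4\le r\le5$, degree theory gives $\partial Q_r\subset f(A)$. So $S_r:=\{\varrho=r\}=f^{-1}(\partial Q_r)$ is a sphere. The last step below is a form of Kneser's normalization [Kn].

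**Lemma A.2.** *Assume (A.1). Let $4\le r'<r''\le5$, and let $N\ge100$ be an integer. There are $r\in(r',r'')$ and a polyhedral sphere $\Sigma\subset(S_r)_{4/N}$ with $0\in I(\Sigma)$. After a translation of length at most $1$, it has height at most $(C(M)N/(r''-r'))^{C}$.*

*Proof.* Let $\Gamma$ be the union of the edges of the grid of side $1/N$.

If $n=2$, take any $r$. Mark the midpoint of every edge with exactly one endpoint in $\{\varrho<r\}$. In each square, join the marks in pairs by disjoint segments. This gives disjoint polygons. A half-line of $\Gamma$ from the origin contains an odd number of marks, so one polygon surrounds the origin. Now let $n=3$.

*Step 1: few crossings.* By Fubini's theorem we can translate the grid so that $\varrho$ is absolutely continuous on its lines and $\int_\Gamma|\nabla\varrho|\,d\mathcal H^1\le C(M)N^2$. By the one-dimensional area formula, there is $r$ such that $S_r$ contains no vertex and meets $\Gamma$ in points $z_1,\dots,z_m$, where $m\le C(M)N^2/(r''-r')$.

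*Step 2: a PL sphere with few crossings.* Put $\sigma_0:=f^{-1}|_{\partial Q_r}$. Choose in turn:

- disjoint small balls $U_i$ centred at $z_i$, each meeting $\Gamma$ only in a diameter;
- closed discs $\Delta_i\subset\partial Q_r$ around $f(z_i)$ with $\sigma_0(\Delta_i)\subset U_i$;
- closed coordinate cubes $P_i\subset U_i$ centred at $z_i$ with $\sigma_0^{-1}(P_i)\subset\operatorname{int}\Delta_i$;
- closed discs $\Delta_i'$ around $f(z_i)$ with $\sigma_0(\Delta'_i)\subset\operatorname{int}P_i$.

By (K3) there is a nearby PL embedding $\sigma$, transversal to each $\partial P_i$, that satisfies the same inclusions and $\sigma^{-1}(\Gamma)\subset\bigcup\Delta_i'$.

Let $Z$ be the closure of the component of $\partial Q_r\setminus\sigma^{-1}(\bigcup\partial P_i)$ that contains the complement of $\bigcup\Delta_i$. The complement of $Z$ consists of discs, each lying in some $\Delta_i$. Among those in $\Delta_i$, one contains $\Delta'_i$. The others are mapped into $U_i\setminus\Gamma$. Their boundary curves therefore do not link the line through $z_i$, and do not separate the two points of $\Gamma\cap\partial P_i$.

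Cap the boundary circles of $\sigma(Z)$ in each $P_i$, taking one of these two points as $o$. We get a PL sphere $S'$ that meets $\Gamma$ transversally, at most once in each $P_i$ and nowhere else. It has a parametrization by $\partial Q_r$ within distance $1$ of the identity, so it surrounds $Q_2$. A small translation puts it in general position with respect to the faces of the grid.

*Step 3: normalization.* The sphere $S'$ meets the faces of the grid in arcs and closed curves. Let $\mathcal G$ be the graph formed by the arcs. It meets the boundary of each grid cube in disjoint circles.

Attach an abstract disc to $\mathcal G$ along each of these circles. The result is homeomorphic to a thin neighbourhood of $\mathcal G$ in $S'$ with its boundary circles filled by discs. That neighbourhood is planar, so the result is a disjoint union of spheres.

We realize this surface as follows. Move the crossing points along their edges, preserving their order, to multiples of $1/(N(m+1))$. In each face join the same pairs as before, by capping. Then cap the circles in each cube. The resulting embedded surface has height at most $(N(m+1))^C$, and it lies in the grid cubes that contain some $z_i$.

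A half-line of $\Gamma$ starting near the origin pierces this surface as often as it pierces $S'$, hence an odd number of times. So one of the spheres surrounds the origin. ∎

## Appendix B

We first fill a hole at finite cost. The idea is to shrink the source and the target by nearly the same factor. This preserves the energy density up to a controlled error, while the volume decreases much faster. The shrinking maps are a quantitative version of those of Brown [Br].

**Lemma B.1.** *Under (A.1) there is an admissible $v$ on $Q_9$ with $v=f$ on $Q_9\setminus Q_6$, $\|v\|\le10$ and $E(v,Q_9)\le C(M)$.*

*Proof.* Constants may depend on $M$.

*Step 1: nested cells.* For $3<r<6$ the sets $\{\varrho<r\}$ and $\{\varrho>r\}$ are connected. Otherwise $\|f\|$ would have a positive local minimum or a local maximum, although $f$ is open. Also, $\varrho$ is Hölder continuous with constant $C$.

Put $r_k:=4+1/k$ for $k\ge1$. Choose $N\le(Ck)^C$ such that $\varrho$ varies by less than $(r_k-r_{k+1})/4$ over distances $10/N$. Apply Lemma A.2 to the middle third of $(r_{k+1},r_k)$, and then Lemma A.1 with some $H\ge N$.

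By connectedness, $\{\varrho\le r_{k+1}\}$ lies inside $\Sigma$ and $\{\varrho\ge r_k\}$ lies outside. Both are at distance at least $2/N$ from $\Sigma$. We obtain locally $L_k$-bi-Lipschitz homeomorphisms $g_k:Q_1\to D_k$, with $2\le L_k\le(Ck)^C$ and
$$(\{\varrho\le r_{k+1}\})_{1/L_k}\subset D_k\subset\{\varrho<r_k\}.\tag{B.1}$$
Hence $\bigcap D_k=\{\varrho\le4\}$, and $g_k^{-1}(D_{k+1})\subset\overline{Q_{1-2d_k}}$ with $d_k:=\frac12L_k^{-2}$.

*Step 2: shrinking the source.* Put $\mu_k:=\exp(1-k^3)$ and $\lambda_k:=\mu_{k+1}/\mu_k$. Write $\Lambda_k$ for any quantity of the form $\exp(Ck^2)$. Such a quantity bounds both $\lambda_k^{-1}$ and $L_1\cdots L_k$.

We call a map $x\mapsto s(\|x\|)x/\|x\|$ *radial* with profile $s$. Let $s_k$ be the radial map whose profile is $\lambda_kt$ for $t\le1-2d_k$, is $t$ for $t\ge1-d_k$, and is affine in between. Define $h_k:=g_k\circ s_k\circ g_k^{-1}$ on $D_k$ and $h_k:=\mathrm{id}$ elsewhere. This homeomorphism preserves orientation, and
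$$\langle\nabla h_k\rangle\le\Lambda_k\ \text{ a.e.},\qquad\langle\lambda_k^{-1}\nabla h_k\rangle\le L_k^2\ \text{ a.e. on }D_{k+1}.$$

Put $\alpha_k:=h_1\circ\dots\circ h_k$. Since $h_j(D_j)=D_j$ and $\lambda_1\cdots\lambda_{k-1}=\mu_k$, the chain rule gives
$$\langle\mu_k^{-1}\nabla\alpha_k\rangle\le\Lambda_k\quad\text{a.e. on }D_k.\tag{B.2}$$
The sets $\alpha_k(D_k)$ are compactly nested and have diameter at most $\mu_k\Lambda_k$. They shrink to a point $x_*$.

Outside $D_{k+1}$ we have $\alpha_j=\alpha_k$ for all $j\ge k$. Thus $\alpha:=\lim\alpha_k$ is a locally bi-Lipschitz homeomorphism of $\{\varrho>4\}$ onto $\mathbb R^n\setminus\{x_*\}$. It is the identity outside $D_1\subset Q_6$.

*Step 3: shrinking the target.* Let $\beta$ be the radial map on $\{\|y\|>4\}$ whose profile is $t$ for $t\ge5$, equals $5\mu_k$ at $r_k$, and is affine in between. On $Z_k:=D_k\setminus D_{k+1}$, (B.1) gives $r_{k+2}<\|f\|<r_k$. Therefore
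$$\langle\mu_k^{-1}\nabla\beta(f)\rangle\le\Lambda_k\quad\text{a.e. on }Z_k.\tag{B.3}$$

Define $v:=\beta\circ f\circ\alpha^{-1}$ and $v(x_*):=0$. This map is continuous and equals $f$ outside $Q_6$. In $\nabla v=\nabla\beta\,\nabla f\,(\nabla\alpha)^{-1}$ the factors $\mu_k$ cancel. By (2.1), (B.2), (B.3) and a change of variables,
$$E(v,\alpha(Z_k))\le\mu_k^n\exp(Ck^2)\,E(f,Z_k)\le C\,E(f,Z_k).$$
The same bound holds on $Q_9\setminus D_1$. Summing gives $E(v,Q_9)\le C$. A point is removable for continuous maps with gradient in $L^p$, so $v$ is admissible. ∎

We also need the relative Smale–Hirsch theorem [H, Gr] in the following form.

*Let $\sigma\subset\mathbb R^n$ be a closed cube of dimension $k$, with $1\le k<n$. Let $\pi$ be a smooth immersion into $\mathbb R^n$ of a neighbourhood of its relative boundary $\partial\sigma$. Let $A:\sigma\to GL(n)$ be continuous, with $A=\nabla\pi$ on $\partial\sigma$. Then the germ of $\pi$ extends to an immersion of a neighbourhood of $\sigma$, whose gradient on $\sigma$ is homotopic to $A$ relative to $\partial\sigma$.*

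*Proof of Lemma 3.2.* We may assume $h=1$. Decompose $U$ into the maximal closed dyadic cubes $P$ with $\ell(P)\le1$ and $3P\subset U$. Touching cubes have sides within a factor $2$. Let $K$ be the union of those of side $1$. These are the closed lattice cubes contained in $U$.

Call a *cell* any proper face of one of the cubes that contains no smaller face, of the same dimension, of another cube. The cells form a locally finite cell decomposition of $\bigcup\partial P$.

*Step 1: an immersion with finitely many local forms.* We construct a germ of an orientation-preserving immersion $\pi$ along $\bigcup\partial P$, by induction on the dimension of the cells.

- Along the cells contained in $K$, put $\pi:=\mathrm{id}$.
- At any other vertex $z$, put $\pi(x):=\lfloor z\rfloor+(x-z)/\ell_z$. Here $\ell_z$ is the largest side of a cube containing $z$, and the integer part is taken in each coordinate.
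- Extend over the remaining $1$-cells by the Smale–Hirsch theorem, with $A$ a path of positive multiples of the identity.
- If $n=3$, then $\nabla\pi$ is now null-homotopic around the boundary of each $2$-cell. The theorem extends $\pi$ over the remaining $2$-cells.

We make the choices as follows. Normalize a germ on a cell $\sigma$ by a translation and dilation of the source that takes $\sigma$ to a coordinate unit cube. In the target, subtract the integer part of the lowest corner of $\sigma$. Whenever two cells have the same normalized boundary germ, use the same normalized extension. We do this simultaneously for all sets $U$.

At vertices and on cells in $K$, only finitely many normalized germs occur. The boundary of a cell consists of boundedly many cells in finitely many relative positions. By induction, only finitely many normalized germs occur in each dimension.

Consequently there are finitely many normalized germs along the boundaries $\partial P$, and finitely many configurations of two touching cubes with their germs. Fix representatives. We obtain dimensional constants $\tau$, $c$, $C$ with the following properties, once $P$ is rescaled to $\overline{Q_1}$:

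- $\pi$ is defined on $\{|\,\|x\|-1|<3\tau\}$, and takes values within distance $C$ of the original cube $P$;
- for $|\,\|x\|-1|\le\tau$, it is $C$-bi-Lipschitz on the ball $B_c(x)$;
- the representatives for touching cubes agree within distance $c$ of their intersection.

*Step 2: pulling back.* Let $\ell(P)<1$, and rescale as above. Take $R_*$ large and $\varepsilon_*$ small, depending only on $n$. For $x$ in the shell $A_\tau:=\{|\,\|x\|-1|<\tau\}$ there is a unique $f_P(x)\in B_c(x)$ with
$$\pi(f_P(x))=u(\pi(x)).$$
We have $|f_P-\mathrm{id}|\le C\varepsilon_*$. Since $\pi$ has bounded multiplicity, (2.1) gives $E(f_P,A_\tau)\le CM$.

The map $f_P$ is injective. Indeed, $f_P(x)=f_P(x')$ gives $|x-x'|\le C\varepsilon_*$. It also gives $\pi(x)=\pi(x')$, because $u$ is injective. Hence $x=x'$.

In the original coordinates, the maps $f_P$ of touching cubes agree near their intersection. They equal $u$ near $P\cap K$.

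*Step 3: filling.* Conjugate $f_P$ by a fixed bi-Lipschitz radial homeomorphism of $\mathbb R^n$ that maps $A_\tau$ onto $A$ and $\partial Q_1$ onto $\partial Q_8$. If $\varepsilon_*$ is small, again depending only on $n$, then (A.1) holds with $CM$ in place of $M$.

Apply Lemma B.1 and return to the original coordinates. We obtain $v$ on $P$, equal to $f_P$ near $\partial P$, with
$$E(v,P)\le C(M)|P|,\qquad|v-\mathrm{id}|\le C(n)\,\ell(P).$$
Put $v:=u$ on $K$. The pieces match, so $v\in W^{1,p}_{\rm loc}(U)$ and $E(v,U)\le M+C(M)|U|$. Finally, $v-\mathrm{id}$ is continuous and tends to zero at $\partial U$. Hence it belongs to $W^{1,p}_0(U)$. ∎
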